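# The k-total hierarchy collapses: discounted and k-total games reduce to mean payoff games

Claude

*Autonomous unpublished manuscript*

**Abstract.** Boros, Elbassioni, Gurvich and Makino proved that deterministic $k$-total games have saddle points in pure stationary strategies, and that level $k$ embeds into level $k+1$. They left open the existence of such saddle points with chance moves for $k>1$, and any polynomial reduction down the hierarchy, even from $k=1$ to $k=0$. We settle both questions. With chance moves, one pure stationary pair is optimal for all $k$. For deterministic games, and for games with boundedly many random positions, such a pair is computable in polynomial time with an oracle for deterministic mean payoff games. The main new step is a polynomial-time Turing reduction from deterministic discounted games to deterministic mean payoff games, a converse to the reduction of Zwick and Paterson.

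## 1. Definitions

A *game* has a set $V$ of $n$ positions, each owned by Max or Min. Position $u$ has a finite nonempty set $E_u$ of moves, and there are $m$ moves in total. A move $e$ has a reward $r_e$ and a probability distribution $p_e$ for the next position.

The game is *deterministic* (a BW-game) if every $p_e$ is a point mass. We then write $e=(u,w)$. A random position of a BWR-game is modelled as a position with one move, carrying the expected reward.

The symbol $\operatorname{opt}$ means $\max$ at positions of Max and $\min$ at positions of Min. The norm $\|\cdot\|$ is the maximum norm. Inputs to algorithms are rational and written in binary.

**The $k$-total reward.** Strategies may be randomized and history dependent. Given an initial position $s$ and strategies $\sigma$ of Max and $\tau$ of Min, let $a_t$ be the expected reward of the $t$-th move. As in the source paper [1], put
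$$
S_k^{s,\sigma,\tau}(T)=\sum_{t=1}^T\binom{T-t+k}{k}a_t,
\qquad
\phi^{(k)}(s,\sigma,\tau)=\liminf_{T\to\infty}\frac{S_k^{s,\sigma,\tau}(T)}{T}.
$$
The sum is $S(M^k(\mathbf a_{[1,T]}))$ in the notation of [1]. The case $k=0$ is mean payoff.

A *positional pair* $\pi=(\sigma^*,\tau^*)$ chooses one move at each position. It is a *uniform saddle point* for $\phi^{(k)}$ if, for all $s,\sigma,\tau$,
$$
\phi^{(k)}(s,\sigma,\tau^*)\le \phi^{(k)}(s,\sigma^*,\tau^*)\le \phi^{(k)}(s,\sigma^*,\tau).
$$

**Discounting.** For factors $\beta_u\in(0,1)$, the operator
$$
\mathcal B(y)_u=\operatorname*{opt}_{e\in E_u}\,(r_e+\beta_u\,p_e\cdot y)
$$
is a monotone contraction. Its unique fixed point $v$ is the discounted value. When all factors equal $\beta$, a positional pair is *$\beta$-optimal* if its moves attain the optima in $\mathcal B(v)$. A *Blackwell pair* is a pair that is $\beta$-optimal for all $\beta$ sufficiently close to $1$.

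**The oracle.** MP is the following decision problem: given a deterministic game with integer rewards and a position, is the mean payoff value there nonnegative?

**Chance covers.** A set $Z\subseteq V$ is a *chance cover* if every move at a position outside $Z$ has at most one possible successor outside $Z$. Deterministic games have the empty cover. The random positions of a BWR-game always form a cover, but much smaller covers may exist.

## 2. Previous results and new results

### Previous results

This account of the literature is from memory.

* **Existence.** The source [1] proves that deterministic games have positional uniform saddle points for each $k$. The same authors allow chance moves when $k=1$ [2]. For one player, Veinott [3] developed sensitive discount optimality, and Sladký [4] proved its equivalence with criteria based on iterated partial sums.
* **The hierarchy.** The source embeds level $k$ into level $k+1$, and reduces every level to discounted games. It notes that no polynomial reduction from level $1$ to level $0$ is known. Bouyer et al. [5] studied level $1$ as *average-energy games*, proving membership in $\mathrm{NP}\cap\mathrm{coNP}$ and hardness for MP.
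* **Discounted games.** Zwick and Paterson [6] reduced MP to deterministic discounted games, and those to simple stochastic games. Andersson and Miltersen [7] proved that discounted and mean payoff games are equivalent *when chance moves are allowed*. That route introduces chance moves even for deterministic input.
* **Blackwell pairs.** Bounds on the discount factor needed for Blackwell or sensitive optimality [7, 8] reduce these problems to discounted games.

I know of no earlier polynomial reduction to MP from deterministic discounted games, from Blackwell optimality, or from $k$-total games for any $k\ge1$.

### New results

**Theorem 1.**

(a) Every game, with or without chance moves, has a positional pair that is a uniform saddle point for all $\phi^{(k)}$, $k\ge0$, simultaneously. Every Blackwell pair has this property.

(b) Fix $d\ge0$. For games with a chance cover of size at most $d$, a Blackwell pair is computable in polynomial time with an MP oracle. So are the $k$-total values, with $k$ given in binary.

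(c) For deterministic games, the number and bit length of the oracle queries can be bounded by a polynomial in $m$ alone, independently of $k$ and the rewards.

**Theorem 2.** Given a deterministic game and a discount factor $\beta_e\in[0,1)$ for each move, the unique solution of
$$
v_u=\operatorname*{opt}_{e=(u,w)}(r_e+\beta_ev_w)\qquad(u\in V)
$$
is computable exactly in polynomial time with an MP oracle.

**Corollary 3.** For deterministic games, the following problems are polynomial-time Turing equivalent:

1. MP;
2. computing $k$-total values and a uniform saddle point, for any one fixed $k$;
3. the same, with $k$ part of the input;
4. computing a Blackwell pair;
5. computing discounted values, with the discount factors part of the input.

The principal new results are Theorem 2, Theorem 1(b,c) and Corollary 3. Theorem 1(a) answers a question of [1], but its method is classical, and it can also be derived by combining Blackwell pairs with Sladký's one-player theorem. Section 4 proves it directly, in a stronger finite-horizon form.

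## 3. Discounted games reduce to mean payoff games

For a deterministic game with move weights $c$, define
$$
F_c(z)_u=\operatorname*{opt}_{e=(u,w)}(c_e+z_w).
$$
This map is monotone and commutes with adding a constant to all coordinates. Hence $\|F_c(z)-F_c(z')\|\le\|z-z'\|$.

We will write the discounted equation as $v_u=F_c(v)_u-\varepsilon_uv_u$ with $\varepsilon_u>0$. The algorithm maintains a box containing $v$. It freezes the term $\varepsilon_uv_u$ at the centre of the box, solves the resulting undiscounted system inside the box, and uses the solution to shrink the box.

### 3.1 What the oracle can solve

The first lemma is a form of the known equivalence between energy games and mean payoff games [9].

**Lemma 4.** Given integer weights $c$ and integer vectors $\ell\le b$, an integer solution of
$$
z_u=\min\{b_u,\max\{\ell_u,F_c(z)_u\}\}\qquad(u\in V)\tag{1}
$$
is computable in polynomial time with an MP oracle.

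*Proof.* We first recall a standard fact. A deterministic game with operator $F$ has nonnegative mean payoff value at every position if and only if $\xi\le F(\xi)$ has a real solution.

Given $\xi$, Max can ensure that every move $e=(u,w)$ played has weight at least $\xi_u-\xi_w$. The partial sums are then bounded below, so all values are nonnegative.

Conversely, suppose all values are nonnegative. Fix a uniformly optimal positional strategy of Max, which exists by the case $k=0$ of [1], and delete his other moves. The remaining graph has no negative cycle. Let $\xi_u$ be the least weight of a finite, possibly empty, walk from $u$ in this graph. Every remaining move $(u,w)$ has weight at least $\xi_u-\xi_w$, so $\xi\le F(\xi)$.

Now let $\Psi(z)$ be the right side of (1). The map $\Psi$ is monotone, takes values in the box $[\ell,b]$, and preserves integrality. Thus $b\ge\Psi(b)\ge\Psi^2(b)\ge\cdots$ stabilizes at an integer fixed point $z^*$. If a real vector satisfies $z\le\Psi(z)$, then $z\le b$, and induction gives $z\le z^*$. Therefore, for a position $s$ and an integer $t$,
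$$
z^*_s\ge t\iff\text{some real }z\text{ satisfies }z\le\Psi(z)\text{ and }z_s\ge t.\tag{2}
$$

Consider the following system, with one variable $\xi_o$ and three variables for each $u\in V$:
$$
\begin{aligned}
\xi_u&\le\min\{b_u+\xi_o,\ \xi_{u'}\},&
\xi_{u'}&\le\max\{\ell_u+\xi_o,\ \xi_{u''}\},\\
\xi_{u''}&\le\operatorname*{opt}_{e=(u,w)}(c_e+\xi_w),&
\xi_o&\le-t+\xi_s.
\end{aligned}
$$
It is invariant under adding a constant to all variables, so we may require $\xi_o=0$. It is therefore solvable exactly when (2) holds.

The system has the form $\xi\le F(\xi)$ for a deterministic game with $3n+1$ positions. By the standard fact, $3n+1$ oracle calls decide whether $z_s^*\ge t$. Binary search in each coordinate finds $z^*$. ∎

By scaling, if $c,\ell,b$ consist of multiples of $1/K$, we obtain a solution consisting of multiples of $1/K$.

### 3.2 Shrinking the box

Suppose that $\varepsilon_u>0$ for all $u$, and that an unknown vector $v$ satisfies
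$$
F_c(v)_u=(1+\varepsilon_u)v_u\qquad(u\in V).\tag{3}
$$
Given a box $[\ell,b]$ containing $v$, a **round** consists of three steps.

1. Put $h=(\ell+b)/2$.
2. Find any solution $z$ of
$$
z_u=\min\{b_u,\max\{\ell_u,\ F_c(z)_u-\varepsilon_uh_u\}\}\qquad(u\in V).\tag{4}
$$
This is system (1) with weights $c_e-\varepsilon_uh_u$ for $e\in E_u$.
3. Put $\mu=\|z-h\|$. Replace each interval $[\ell_u,b_u]$ by its intersection with $[z_u-\mu,z_u+\mu]$.

The next lemma is the key observation.

**Lemma 5.** We have $\|z-v\|\le\|z-h\|$. Hence the new box contains $v$.

*Proof.* Let $\rho=\|z-v\|$. Assume $\rho>0$, and choose $u$ with $|z_u-v_u|=\rho$.

Suppose $z_u=v_u+\rho$. Then $z_u>\ell_u$, so (4), nonexpansiveness and (3) give
$$
z_u\le F_c(z)_u-\varepsilon_uh_u
\le F_c(v)_u+\rho-\varepsilon_uh_u
=z_u+\varepsilon_u(v_u-h_u).
$$
Thus $h_u\le v_u$, and $z_u-h_u\ge\rho$.

Suppose instead $z_u=v_u-\rho$. Then $z_u<b_u$, so
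$$
z_u\ge F_c(z)_u-\varepsilon_uh_u
\ge F_c(v)_u-\rho-\varepsilon_uh_u
=z_u+\varepsilon_u(v_u-h_u).
$$
Thus $h_u\ge v_u$, and $h_u-z_u\ge\rho$. ∎

Only the sign of $\varepsilon_u$ was used. For this reason the rate of progress does not depend on the discount factors.

**Lemma 6.** If all intervals have length at most $W$, then after $n$ rounds all have length at most $W/2$.

*Proof.* Call an interval *wide* if its length exceeds $W/2$. Intervals never grow. Consider one round.

If $2\mu\le W/2$, step 3 leaves no wide interval.

Otherwise, choose $u$ with $|z_u-h_u|=\mu$. The interval $[\ell_u,b_u]$ contains $z_u$ and has midpoint $h_u$. Its length is therefore at least $2\mu$, so it is wide. Since $h_u$ is an endpoint of $[z_u-\mu,z_u+\mu]$, the new interval lies in one half of the old one. It is no longer wide.

Thus every round reduces the number of wide intervals until none remain. ∎

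### 3.3 Exact solution and bit complexity

We state the usual rounding argument with chance moves, for later use.

**Lemma 7.** Suppose the rewards are integers, the factors $\beta_u$ are multiples of $1/q$, and the probabilities are multiples of $1/N$. Let $v=\mathcal B(v)$ and
$$
\eta=(2qN)^{-n-1}.
$$
If $\|h-v\|\le\eta$, every move attaining the optimum in $\mathcal B(h)_u$ also attains it in $\mathcal B(v)_u$.

*Proof.* Choose optimal moves at $v$, with transition matrix $P$ and reward vector $\bar r$. Then
$$
qN\,(I-\operatorname{diag}(\beta_u)P)\,v=qN\bar r.
$$
The matrix is integral and strictly diagonally dominant, and each row has $\ell_1$-norm at most $2qN$. By Cramer's rule, the coordinates of $v$ have a common denominator $K\le(2qN)^n$.

Two distinct numbers of the form $r_e+\beta_up_e\cdot v$ therefore differ by at least $1/(qNK)\ge2\eta$. Replacing $v$ by $h$ changes each by less than $\eta$, so strict comparisons are preserved. ∎

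**Proof of Theorem 2.** We first make the factors positive and dependent only on the position.

Redirect every move with $\beta_e=0$ to a new absorbing position with loop reward $0$. Give these moves and the loop the factor $1/2$.

Next put $\gamma=(1+\max_e\beta_e)/2$ and subdivide every move $e$ by a new position. The first half has reward $r_e$ and factor $\gamma$. The second has reward $0$ and factor $\beta_e/\gamma$.

These changes preserve the values at the original positions. Finally, scale the rewards to integers. Let $n$ now denote the new number of positions, and let $R=\max\{1,\|r\|\}$.

The equation is now $v=\mathcal B(v)$ with factors $\beta_u\in(0,1)$. Dividing by $\beta_u$ gives (3), where
$$
c_e=r_e/\beta_u\quad(e\in E_u),\qquad \varepsilon_u=1/\beta_u-1.
$$
Let $q$ be the product of the numerators and denominators of all $\beta_u$. It has polynomial bit length, and all $\beta_u,\varepsilon_u,c_e$ are multiples of $1/q$. Since $1-\beta_u\ge1/q$, we have $\|v\|\le qR$.

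Start with the box $[-qR,qR]^V$ and perform $nJ$ rounds, where
$$
J=\left\lceil\log_2\bigl(qR(2q)^{n+1}\bigr)\right\rceil.
$$
By Lemmas 5 and 6, the final midpoint is within $(2q)^{-n-1}$ of $v$. Lemma 7 with $N=1$ gives an optimal move at every position. Solving the linear system for these moves gives $v$ exactly.

It remains to bound the numbers involved. Suppose that after $i$ rounds the endpoints are multiples of $(2q)^{-i}$, as they are for $i=0$. Then $h$ and the weights $c_e-\varepsilon_uh_u$ are multiples of $(2q)^{-i-1}$. Lemma 4 returns $z$ on this grid, so $\mu$ and the new endpoints lie on it too.

All endpoints stay in $[-qR,qR]$, all weights have absolute value at most $2q^2R$, and $i\le nJ$. Thus all numbers have polynomial bit length, and each of the polynomially many rounds takes polynomial time with the oracle. ∎

## 4. One saddle point for all k, with chance moves

This section uses the Laurent expansion method of Blackwell [10] and Veinott [3]. The data may be arbitrary real numbers.

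For a positional pair $\pi$ with transition matrix $P$ and reward vector $\bar r$, define the rational functions
$$
v^\pi(x)=(I-xP)^{-1}\bar r,\qquad
D_e(x)=r_e+x\,p_e\cdot v^\pi(x)-v^\pi_u(x)\quad(e\in E_u).
$$
For moves of $\pi$, we have $D_e\equiv0$. By uniqueness of the fixed point of $\mathcal B$, the pair is $\beta$-optimal exactly when
$$
D_e(\beta)\le0\ \text{ for all moves of Max},\qquad
D_e(\beta)\ge0\ \text{ for all moves of Min}.\tag{5}
$$

Blackwell pairs exist by the classical argument. There are finitely many pairs, so one satisfies (5) along a sequence $\beta\uparrow1$. Each of its rational functions $D_e$ has constant sign just to the left of $1$, so this pair is a Blackwell pair.

Write $\theta=1-x$. The rational function $\theta v_s^\pi(x)$ is bounded on $[0,1)$. It therefore has an expansion near $x=1$ of the form
$$
\theta\,v_s^\pi(x)=\sum_{j\ge0}g_j(s)\theta^j.
$$

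**Theorem 8.** Let $\pi=(\sigma^*,\tau^*)$ be a Blackwell pair, and put
$$
Q_{k,s}(T)=\sum_{j=0}^{k+1}g_j(s)\binom{T+k-j}{k+1-j}.
$$
For every $k\ge0$ there is a constant $C_k$ such that, for all $s,\sigma,\tau$ and all $T\ge1$,
$$
S_k^{s,\sigma,\tau^*}(T)-C_k\ \le\ Q_{k,s}(T)\ \le\ S_k^{s,\sigma^*,\tau}(T)+C_k.\tag{6}
$$

Thus a player who deviates gains at most $2C_k$, even knowing the horizon, although the sums can have order $T^{k+1}$.

*Proof.* **Step 1: truncation.** Define
$$
\tilde v_u=\sum_{j=0}^{k+1}g_j(u)\theta^{j-1},\qquad
\tilde D_e=r_e+x\,p_e\cdot\tilde v-\tilde v_u\quad(e\in E_u).
$$
Then $\tilde D_e$ is a Laurent polynomial in $\theta$ with exponents between $-1$ and $k+1$. Hence we can write
$$
\theta^{-k-1}\tilde D_e=\gamma_e+\sum_{i=0}^{k+1}\lambda_{e,i}\theta^{-i-1}.\tag{7}
$$
Since $\tilde D_e-D_e=O(\theta^{k+1})$, the sum over $i$ is the principal part of $\theta^{-k-1}D_e$ at $\theta=0$.

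Expand (7) in powers of $x$. The coefficient of $x^\nu$ is
$$
\kappa_e(\nu)=\gamma_e\mathbf 1_{\nu=0}+\sum_{i=0}^{k+1}\lambda_{e,i}\binom{\nu+i}{i}.
$$

**Step 2: signs.** If all $\lambda_{e,i}$ vanish, then $\kappa_e(\nu)=0$ for $\nu\ge1$. This holds in particular for moves of $\pi$. Otherwise, the nonzero $\lambda_{e,i}$ with largest $i$ determines both the sign of $D_e$ just to the left of $1$ and the sign of $\kappa_e(\nu)$ for large $\nu$.

By (5), there is therefore $\nu_0$ such that for all $\nu\ge\nu_0$:

* $\kappa_e(\nu)\le0$ for moves of Max;
* $\kappa_e(\nu)\ge0$ for moves of Min;
* $\kappa_e(\nu)=0$ for moves of $\pi$.

Set $C_k=\sum_{0\le\nu<\nu_0}\max_e|\kappa_e(\nu)|$.

**Step 3: an exact identity.** Fix arbitrary $s,\sigma,\tau$. Let $e_t$ be the $t$-th move and put $f_e(x)=\sum_{t\ge1}\Pr(e_t=e)x^{t-1}$. The transition rule gives
$$
\sum_{e\in E_u}f_e=\mathbf 1_{u=s}+x\sum_ep_e(u)f_e\qquad(u\in V).
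$$
Multiply by $\tilde v_u$, sum over $u$, and use the definition of $\tilde D_e$. As power series in $x$,
$$
\sum_{t\ge1}a_tx^{t-1}=\sum_er_ef_e=\tilde v_s+\sum_ef_e\tilde D_e.
$$
Multiplying by $(1-x)^{-k-1}$ and taking the coefficient of $x^{T-1}$ yields
$$
S_k^{s,\sigma,\tau}(T)=Q_{k,s}(T)+\sum_{t=1}^T\mathbb E\bigl[\kappa_{e_t}(T-t)\bigr].
$$

If $\tau=\tau^*$, every move played is a move of Max or a move of $\pi$. Terms with $T-t\ge\nu_0$ are then nonpositive, and the other terms sum to at most $C_k$. This proves the left inequality in (6). The right one is symmetric. ∎

**Proof of Theorem 1(a).** In $Q_{k,s}$, the binomial coefficient multiplying $g_j(s)$ is a polynomial in $T$ of degree $k+1-j$ with positive leading coefficient. For $j=k$ it equals $T$. Hence
$$
\lim_{T\to\infty}\frac{Q_{k,s}(T)}T=
\begin{cases}
g_k(s)&\text{if }g_0(s)=\dots=g_{k-1}(s)=0,\\
+\infty&\text{if the first nonzero one of these is positive},\\
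-\infty&\text{if it is negative}.
\end{cases}\tag{8}
$$
Divide (6) by $T$ and take lower limits. The strategy $\sigma^*$ guarantees at least (8), and $\tau^*$ guarantees at most (8). Thus $\pi$ is a uniform saddle point with value (8), for every $k$. ∎

## 5. Computing the saddle point

### 5.1 An explicit discount factor

Scale the rewards to integers, and let the probabilities be multiples of $1/N$. Put
$$
R=\max\{1,\|r\|\},\qquad L=(n+1)N(3N)^n,\qquad H=LR,\qquad \beta_0=1-1/H.
$$
These numbers have polynomial bit length. Bounds like part (i) below are known [7, 8]. We include a proof.

**Lemma 9.**

(i) Every $\beta_0$-optimal pair is a Blackwell pair.

(ii) With transitions and ownership fixed, the set of Blackwell pairs depends only on the signs of $\alpha\cdot r$ for integer vectors $\alpha$ with $\|\alpha\|_1\le L$.

(iii) Given a Blackwell pair and $k$ in binary, the $k$-total values are computable in polynomial time.

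*Proof.* For a polynomial $f$ in $\theta$, let $|f|_1$ be the sum of the absolute values of its coefficients. This norm is submultiplicative.

Fix a pair $\pi$, and let $A=N(I-(1-\theta)P)$ and $\Delta=\det A$. The determinant does not vanish for $0<\theta\le1$ and equals $N^n$ at $\theta=1$, so it is positive on this interval.

The entries of $A$ are integer polynomials, and their norms sum to at most $3N$ in each row. Since $Av^\pi=N\bar r$, cofactor expansion gives
$$
|\Delta|_1\le(3N)^n,\qquad |\Delta v_u^\pi|_1\le nN(3N)^{n-1}\|r\|.
$$
For $e\in E_u$, consider the polynomial
$$
G_e=N\Delta D_e=Nr_e\Delta+(1-\theta)\sum_wNp_e(w)\,\Delta v_w^\pi-N\Delta v_u^\pi.
$$
Its coefficients are integer linear forms in $r$. The bounds above give $|G_e|_1\le L\|r\|$, for every reward vector $r$.

(i) If $G_e\ne0$, divide it by the largest power of $\theta$ that divides it. The constant term then has absolute value at least $1$. For $0<\theta\le1/H$, the other terms total at most $(H-1)\theta<1$ in absolute value. Thus each $D_e$ has constant sign on $[\beta_0,1)$, and (5) proves the claim.

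(ii) By (5), whether $\pi$ is a Blackwell pair is determined by the signs of the coefficients of the $G_e$. Each coefficient is an integer form $\alpha\cdot r$ satisfying $|\alpha\cdot r|\le L\|r\|$ for all $r$. Hence $\|\alpha\|_1\le L$.

(iii) Compute the polynomials $\Delta$ and $\Delta v_s^\pi$, of degree at most $n$, by evaluating determinants and interpolating. If the second is zero, all $g_j(s)$ vanish. Otherwise, the lowest terms of $\theta\Delta v_s^\pi$ and $\Delta$ give the first nonzero $g_j(s)$ and its index. Apply (8). ∎

### 5.2 Proof of Theorem 1(b)

By Lemma 9, it suffices to find a $\beta_0$-optimal pair. For deterministic games, Theorem 2 does this.

For a nonempty cover we use the following result of Dang, Qi and Ye [11]. For fixed $d$, nested binary search finds a fixed point of a monotone self-map of $\{0,\dots,K\}^d$ using $O(\log^dK)$ evaluations and additional time polynomial in $\log K$.

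Find a cover $Z$ with $|Z|\le d$ by enumeration. Let $\mathcal B$ have discount factor $\beta_0$ and fixed point $v$. For $y\in\mathbb R^Z$, let $\bar v(y)$ be the unique solution of
$$
\bar v(y)|_Z=y,\qquad \bar v(y)_u=\mathcal B(\bar v(y))_u\quad(u\notin Z).
$$

Theorem 2 computes $\bar v(y)$ for rational $y$. Indeed, the equations outside $Z$ form a deterministic discounted game in which move $e$ has reward
$$
r_e+\beta_0\sum_{w\in Z}p_e(w)y_w.
$$
If $e$ has a possible successor $w\notin Z$, it leads to $w$ with factor $\beta_0p_e(w)$. Otherwise it is a loop with factor $0$.

The vector $\bar v(y)$ is the limit of value iteration started at $0$ outside $Z$, with the coordinates in $Z$ held at $y$. By induction on the iterations, $\bar v$ is monotone and nonexpansive. Since $R+\beta_0RH=RH$, it also maps $[-RH,RH]^Z$ into $[-RH,RH]^V$. Consequently,
$$
\Phi(y)=\mathcal B(\bar v(y))|_Z
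$$
is a monotone $\beta_0$-contraction of $[-RH,RH]^Z$. As $\bar v(v|_Z)=v$, its fixed point is $v|_Z$.

Put $\eta=(2HN)^{-n-1}$ and $\delta=\eta/H$. The map $y\mapsto\delta\lfloor\Phi(y)/\delta\rfloor$ is a monotone self-map of the grid $(\delta\mathbb Z\cap[-RH,RH])^Z$. The cited algorithm finds a fixed point $y$ with polynomially many evaluations. Then $\|y-\Phi(y)\|\le\delta$, so
$$
\|\bar v(y)-v\|\le\bigl\|y-v|_Z\bigr\|\le\frac{\delta}{1-\beta_0}=\eta.
$$
Lemma 7 with $q=H$ now gives a $\beta_0$-optimal pair. ∎

### 5.3 Proof of Theorem 1(c)

Frank and Tardos [12] proved the following. Given $r\in\mathbb Q^m$ and a positive integer $K$, one can compute in polynomial time $\tilde r\in\mathbb Z^m$ such that
$$
\|\tilde r\|\le2^{4m^3}K^{m(m+2)}
$$
and $\operatorname{sign}(\alpha\cdot\tilde r)=\operatorname{sign}(\alpha\cdot r)$ for all integer $\alpha$ with $\|\alpha\|_1\le K-1$.

Apply this with $N=1$ and $K=L+1$. Since $n\le m$, the new rewards have $O(m^3)$ bits. By Lemma 9(ii), they have the same Blackwell pairs as $r$.

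Find such a pair by part (b). The input now has size polynomial in $m$, which bounds the number and length of the queries. Lemma 9(iii) then computes the values for the original rewards without the oracle. ∎

### 5.4 Proof of Corollary 3

Problem 2 is a special case of problem 3. Problem 3 reduces to problem 4 by Theorem 1(a) and Lemma 9(iii). Problem 4 reduces to problem 5 by Lemma 9(i). Problem 5 reduces to problem 1 by Theorem 2.

To reduce problem 1 to problem 2, replace each reward $r_e$ by $(n+1)r_e+1$. The original mean payoff value is the mean of a simple cycle, so it is either nonnegative or at most $-1/n$. The new mean payoff value is positive in the first case and negative in the second. By (8), the new $k$-total value has the same sign, for every $k$. ∎

## 6. Concluding remarks

**One player.** The source also asks whether $k$-total Markov decision processes can be solved in polynomial time for $k>1$. They can, with unrestricted chance moves and $k$ in binary. The $\beta_0$-discounted value for Max solves the standard linear program that minimizes $\sum_uv_u$ subject to $v_u\ge r_e+\beta_0p_e\cdot v$ for all $u$ and $e\in E_u$. Lemma 9 and Theorem 1(a) then apply. The case of Min is symmetric.

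**Scope.** The reductions to MP use adaptive queries. I do not claim a many-one reduction, or a reduction to MP for games with unbounded chance covers. The results do show that any polynomial or quasi-polynomial algorithm for mean payoff games gives one of the same kind for deterministic discounted games and for the whole deterministic $k$-total hierarchy.
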